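# The classification of Dubrovin–Novikov Hamiltonian operators of arbitrary order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the Hamiltonian operators of Dubrovin–Novikov type with invertible leading coefficient, homogeneous or not, for every order $k$ and every number $n$ of components. Their germs correspond bijectively to $nk$-dimensional metric Lie algebras equipped with a skew derivation and a suitable generating subspace. In particular, every homogeneous operator factors as $\partial N_1^{-1}\partial\cdots N_{k-1}^{-1}\partial$, with matrices $N_j$ that are affine-linear in suitable coordinates. We deduce the projective classification in all orders, compute the Poisson cohomology, and find all systems of hydrodynamic type that preserve a homogeneous operator of order at least two.

## 1. Introduction

Let $u(x)$ take values in an open set $U\subset\mathbb R^n$. Let $\mathcal A=C^\infty(U)[u',u'',\dots]$, graded by $\deg u^{(s)}=s$, and let $\partial$ be the total derivative. A *DN operator of order $k\ge1$* is a Hamiltonian operator
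$$P=\sum_{s=0}^k p_s\partial^s,\qquad p_s\in \mathrm{Mat}_n(\mathcal A),\quad \deg p_s\le k-s, \tag{1}$$
whose leading coefficient $g(u)=p_k$ is invertible. It is *homogeneous* if each $p_s$ is homogeneous of degree $k-s$. Both classes are invariant under point transformations $\tilde u=\tilde u(u)$. The problem of classifying these operators goes back to Dubrovin and Novikov in 1984 [DN2].

### Previous results

* **Order 1.** Homogeneous operators are constant in suitable coordinates [DN1]. Non-homogeneous ones are described by Lie algebras with an invariant form and a 2-cocycle [DN2, Mo].
* **Orders 2 and 3.** Homogeneous operators were reduced to algebraic data by Potëmin, Doyle and Balandin–Potëmin [Po, Do, BP]. Their projective classification is due to Ferapontov–Pavlov–Vitolo for $k=3$ [FPV1, FPV2] and to Vergallo–Vitolo for $k=2$ [VV]. The latter raised the question of a projective theory in all orders.
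* **Arbitrary order.** Homogeneous operators carry a flat torsion-free connection [Po, Do], and in fact $k$ flat connections [CC]. Casati and Vitolo [CV] have just proved Mokhov's conjecture [Mo] that they can be written as $\partial R\,\partial$ for $k\ge2$. This form is projectively invariant [LSV]. These are necessary conditions, and they do not say which $R$ occur.
* **Non-homogeneous operators of higher order.** There are results when the top homogeneous part has constant coefficients [Ko, BKM], and algebraic compatibility conditions for orders $3+1$ [LOV].

To my knowledge, no classification was known for any $k\ge4$ and $n\ge2$, even in the homogeneous case.

### New results

A *metric Lie algebra* is a finite-dimensional real Lie algebra with a nondegenerate invariant symmetric form $\langle\,,\rangle$, of any signature.

**Definition.** A *datum of order $k$* is a triple $\mathcal D=(\mathfrak g,D,V)$ consisting of a metric Lie algebra of dimension $nk$, a skew-symmetric derivation, and an $n$-dimensional subspace. With $F_0=0$ and $F_j=V+DV+\dots+D^{j-1}V$, we require
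$$F_k=\mathfrak g,\qquad \langle V,F_{k-1}\rangle=0,\qquad [V,F_j]\subset F_{j+1}\ \text{ for all } j.$$

Given a datum, let $u$ take values in $V$ and put
$$N(u)=D+\operatorname{ad}u,\qquad L=\partial-N(u),\qquad \pi X=\langle X,\cdot\rangle|_V\in V^*.$$
For $u$ near $0$ and any $V^*$-valued function $\alpha$, there is a unique $\mathfrak g$-valued function $S\alpha$ such that
$$\pi S\alpha=\alpha,\qquad LS\alpha\in V. \tag{2}$$
It is given by the explicit recursion (4) below. Define $P_{\mathcal D}=LS$.

**Theorem A.** *The map $\mathcal D\mapsto P_{\mathcal D}$ is a bijection from isomorphism classes of data of order $k$ to germs of DN operators of order $k$ at a point of $U$, taken up to point transformations.*

*In particular, every DN operator has rational coefficients in suitable local coordinates. It can be brought to constant coefficients if and only if $\mathfrak g$ is abelian.*

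Call a metric Lie algebra *$k$-graded* if $\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_k$, with $[\mathfrak g_i,\mathfrak g_j]\subset\mathfrak g_{i+j}$ and with $\langle\mathfrak g_i,\mathfrak g_j\rangle=0$ unless $i+j=k+1$.

**Theorem B.** *Germs of homogeneous DN operators of order $k$, up to point transformations, correspond bijectively to isomorphism classes of pairs $(\mathfrak g,D)$. Here $\mathfrak g$ is $k$-graded, and $D$ is a skew derivation of degree one that maps $\mathfrak g_j$ isomorphically onto $\mathfrak g_{j+1}$ for $j<k$. The operator is*
$$P=\partial\circ N_1(u)^{-1}\circ\partial\circ N_2(u)^{-1}\circ\cdots\circ N_{k-1}(u)^{-1}\circ\partial, \tag{3}$$
*where $u\in\mathfrak g_1$, $N_j(u)=(D+\operatorname{ad}u)|_{\mathfrak g_j}$, and $\mathfrak g_k=\mathfrak g_1^*$.*

This contains the theorem of [CV], which our proof does not use.

The *projective reciprocal transformations* are
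$$\tilde u^i=(a^i_0+a^i_ju^j)/\rho,\qquad d\tilde x=\rho\,dx,\qquad \rho=a^0_0+a^0_ju^j,\qquad a\in GL_{n+1}(\mathbb R).$$
In a $k$-graded metric Lie algebra $\mathfrak d$, call a nonzero $y\in\mathfrak d_1$ *regular* if its centralizer is $\mathbb Ry\oplus\mathfrak d_k$.

**Theorem C.** *Let $k\ge2$. The $n$-component operators (3), up to projective reciprocal transformations, correspond bijectively to isomorphism classes of $k$-graded metric Lie algebras $\mathfrak d$ that have $\dim\mathfrak d_1=n+1$ and contain a regular element.*

For $k=2$ such an algebra is a 3-form in dimension $n+1$, which is the correspondence of [VV]. As in orders 2 and 3, these theorems classify by finite-dimensional algebraic objects, not by a finite list. Explicit cases are worked out in Section 5. Section 6 treats Poisson cohomology and conservation laws.

The construction of $P_{\mathcal D}$ is a reduction of an affine current bracket in the spirit of Drinfeld–Sokolov [DS]. The main point is the converse. Its first step, exchanging high derivatives of odd variables for differentials, follows [Ge, DSK, CC]. We then adapt the method of Euler-like vector fields from [BLM].

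## 2. From data to operators

Write $P'[v]$ for the derivative of $P$ along a variation $\delta u=v$, and $\dagger$ for the formal adjoint. A skew-adjoint operator $P$ is Hamiltonian if and only if the cyclic sum of $\int\alpha\cdot P'[P\gamma]\beta\,dx$ vanishes for all compactly supported $\alpha,\beta,\gamma$ [Ol, §7.1].

Let $\mathcal D$ be a datum. By dimension, $\mathfrak g$ is the direct sum of the $n$-dimensional spaces $\mathfrak g_j=D^{j-1}V$, $1\le j\le k$. The blocks $N_{ij}:\mathfrak g_j\to\mathfrak g_i$ of $N(u)$ vanish for $i>j+1$. The blocks $N_j=N_{j+1,j}$ are invertible at $u=0$, and we work where they are invertible.

Since $\ker\pi=F_{k-1}$, the map $\pi$ identifies $\mathfrak g_k$ with $V^*$. For $S\alpha=\sum\xi_j$, conditions (2) read
$$\xi_k=\alpha,\qquad \xi_j=N_j^{-1}\Big(\partial\xi_{j+1}-\sum_{i>j}N_{j+1,i}\,\xi_i\Big)\quad(j=k-1,\dots,1). \tag{4}$$
So $S$ exists and is unique. The operator $P=P_{\mathcal D}$ is $P\alpha=\partial\xi_1-\sum_iN_{1i}\xi_i$. It has the form (1), with rational coefficients and leading coefficient $(N_{k-1}\cdots N_1)^{-1}$.

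By (2), $\alpha\cdot P\beta=\langle S\alpha,LS\beta\rangle$. Since $N(u)$ is skew,
$$\alpha\cdot P\beta+\beta\cdot P\alpha=\partial\langle S\alpha,S\beta\rangle. \tag{5}$$
Thus $P$ is skew-adjoint.

Now differentiate $\int\langle S\alpha,LS\beta\rangle$ along a compactly supported variation $v$. Since $\pi S=\mathrm{id}$, the values of $S'[v]$ are orthogonal to $V$, while $LS\alpha$ and $LS\beta$ lie in $V$. Hence both terms containing $S'[v]$ vanish, one of them after integration by parts. What remains is
$$\int\alpha\cdot P'[v]\beta=-\int\langle S\alpha,[v,S\beta]\rangle=\int\langle v,[S\alpha,S\beta]\rangle. \tag{6}$$
Put $v=LS\gamma$ and sum cyclically. Because $N(u)$ is a skew derivation, the sum is $\int\partial\langle S\gamma,[S\alpha,S\beta]\rangle=0$. So $P_{\mathcal D}$ is a DN operator.

## 3. From operators to data

Let $P$ be a DN operator on a ball $U$ centred at $0$. Let $\mathfrak m\subset\mathcal A$ be the ideal of functions that vanish at the zero jet $u=u'=\dots=0$.

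Let $\hat{\mathcal A}$ be the exterior algebra over $\mathcal A$ on odd variables $\theta_i^{(s)}$, $s\ge0$, with $\partial\theta^{(s)}=\theta^{(s+1)}$. Let $Q$ be the odd evolutionary derivation, commuting with $\partial$, defined by
$$Qu=P\theta,\qquad Q\theta=\frac12\frac{\delta}{\delta u}\int\theta\cdot P\theta .$$
We use two standard facts ([LZ]; see also [CV, §2.3]). The Jacobi identity is equivalent to $Q^2=0$. The variational Poisson complex of $P$ is $(\hat{\mathcal A}/\partial\hat{\mathcal A},Q)$, graded by the degree in $\theta$.

### 3.1. The Lie algebra

Put
$$du^{(s)}:=Qu^{(s)}=g\,\theta^{(k+s)}+\sum_{t<k+s}c_{st}\theta^{(t)},\qquad \deg c_{st}\le k+s-t. \tag{7}$$
Since $g$ is invertible, $\hat{\mathcal A}$ is freely generated, as an exterior algebra over $\mathcal A$, by the components of the $du^{(s)}$ and of
$$\Theta=(\theta,\theta',\dots,\theta^{(k-1)}).$$
The subalgebra $\Omega$ generated by $\mathcal A$ and the $du^{(s)}$ is the de Rham algebra of the jet space, and $Q|_\Omega=d$. The usual radial homotopy proves the Poincaré lemma for $\Omega$.

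Regard $\Theta$ as a vector in $(\mathbb R^n)^k$. Let $F_j\subset(\mathbb R^n)^k$ consist of the vectors whose first $k-j$ blocks vanish, and put $V=F_1$.

**Lemma 1.** *There are a Lie algebra structure $\mathfrak g$ on $(\mathbb R^n)^k$ and a matrix $C\in GL_{nk}(\mathcal A)$ such that $\xi=C\Theta$ satisfies*
$$Q\xi=\tfrac12[\xi,\xi]. \tag{8}$$
*The matrix $C$ preserves the flag $(F_j)$, and its diagonal blocks depend only on $u$.*

*Proof.* Give $u^{(s)}$ weight $s$ and $\theta^{(s)}$ weight $s-k$. By (1), $Q$ does not raise weight.

Let $\iota$ be the odd $\mathcal A$-linear derivation with $\iota\,du^{(s)}=u^{(s)}$ for $s\ge0$ and $\iota\Theta=0$. By (7) and induction on $s$, the entries of $\iota\theta^{(k+s)}$ lie in $\mathfrak m$ and have degree at most $s$. So $\iota$ does not raise weight, and its image lies in $\mathfrak m\hat{\mathcal A}$.

The even derivation $E=Q\iota+\iota Q$ commutes with $Q$. On $\Omega$ it is the Lie derivative along the Euler field $\sum_{s\ge0}u^{(s)}\cdot\partial/\partial u^{(s)}$. For $s<k$, the element $E\theta^{(s)}=\iota Q\theta^{(s)}$ is linear in the odd variables and has weight at most $s-k$. Hence
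$$E\theta^{(s)}=\sum_{t\le s}B_{st}\theta^{(t)},\qquad B_{st}\in\mathrm{Mat}_n(\mathfrak m),\quad\deg B_{st}\le s-t.$$
We write this as $E\Theta=B\Theta$.

For a jet $z=(u,u',\dots)$, solve the linear equation
$$\frac{\partial Y}{\partial\tau}=-Y\,\frac{B(\tau z)}{\tau},\qquad Y(0,z)=1,\qquad 0\le\tau\le1.$$
Let $\mathcal T$ be the algebra of block lower triangular matrices whose $(s,t)$ block is a real polynomial in $u',u'',\dots$ of degree at most $s-t$. It is finite-dimensional. Since $B(0)=0$, the coefficient $B(\tau z)/\tau$ is a smooth $\mathcal T$-valued function of $(\tau,u)$. Hence so are $Y$ and $Y^{-1}$.

Put $C(z)=Y(1,z)$. It has the stated shape. Uniqueness of solutions gives $Y(\tau,z)=C(\tau z)$, so $EC=-CB$ and $E\xi=0$.

We now have $\hat{\mathcal A}=\Omega\otimes\Lambda(\xi)$, where $\Lambda(\xi)$ is the real exterior algebra on the components of $\xi$, and $E$ acts only on the first factor. A form killed by $E$ is invariant under $z\mapsto\tau z$. Letting $\tau\to0$ shows that it is a constant. Thus $\ker E=\Lambda(\xi)$.

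Since $Q$ commutes with $E$, it preserves this kernel. So $Q\xi^a=\frac12c^a_{bc}\xi^b\xi^c$ with constants $c^a_{bc}$, and $Q^2=0$ is the Jacobi identity for these constants. ∎

**Lemma 2.** *Let $T$ be a derivation of $\hat{\mathcal A}$ that preserves the $\theta$-degree and commutes with $Q$. Then*
$$T\xi=(A+\operatorname{ad}f)\,\xi+df$$
*for a unique derivation $A$ of $\mathfrak g$ and a unique $f\in\mathfrak m\otimes\mathfrak g$.*

*Proof.* Write $T\xi=M\xi+\omega$, with $M\in\mathcal A\otimes\operatorname{End}\mathfrak g$ and $\omega\in\Omega^1\otimes\mathfrak g$. The equation $QT\xi=TQ\xi$ reads
$$dM\,\xi+\tfrac12M[\xi,\xi]+d\omega=[M\xi,\xi]+[\omega,\xi].$$
Its components of degrees $0$, $1$ and $2$ in $\xi$ say that $d\omega=0$, that $dM=\operatorname{ad}\omega$, and that $M$ is a derivation. So $\omega=df$ with $f(0)=0$, and $A=M-\operatorname{ad}f$ is a constant derivation. ∎

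### 3.2. The derivation and the coordinates

By (7), $\partial\Theta=\Gamma\Theta+g^{-1}du$. Here $\Gamma$ is the companion matrix of $g^{-1}P$, and $g^{-1}du$ is placed in the last block $V$. Therefore
$$\partial\xi=N\xi+\omega,\qquad N=(\partial(C)+C\Gamma)C^{-1},\qquad\omega=C|_V\,g^{-1}du.$$
Like $\Gamma$, the matrix $N$ maps $F_j$ into $F_{j+1}$ and induces isomorphisms $F_j/F_{j-1}\to F_{j+1}/F_j$ for $1\le j<k$. The form $\omega$ is a $V$-valued coframe on $U$.

Lemma 2 with $T=\partial$ gives
$$\omega=dw,\qquad N=D+\operatorname{ad}w,$$
where $D$ is a derivation and $w:U\to V$ is a local diffeomorphism with $w(0)=0$. Evaluating at $0$ shows that $F_j=V\oplus DV\oplus\dots\oplus D^{j-1}V$. Since $w(U)$ spans $V$, we also get $[V,F_j]\subset F_{j+1}$.

The identity $(\partial-N)\xi=dw=w_uP\theta$ is linear in $\theta$, so it is an identity of differential operators. Take $w$ as the new coordinate. This replaces $P$ by $w_uPw_u^T$, and we substitute $\theta=w_u^T\alpha$ in $\xi$. Renaming $w$ as $u$, we obtain
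$$(\partial-N(u))\,S=P,\qquad N(u)=D+\operatorname{ad}u. \tag{9}$$
Here $S\alpha$ is an invertible, flag-preserving, $\mathcal A$-linear function of $(\alpha,\dots,\alpha^{(k-1)})$.

### 3.3. The invariant form

Since $P$ is skew-adjoint, Lagrange's identity gives
$$\alpha\cdot P\beta+\beta\cdot P\alpha=\partial K(\alpha,\beta),\qquad K(\alpha,\beta)=\sum_{a+b<k}(-\partial)^a\big(p_{a+b+1}^T\alpha\big)\cdot\beta^{(b)}. \tag{10}$$
The first equation determines $K$, because $\partial$ is injective on bilinear differential expressions. In particular $K$ is symmetric.

The coefficient of $\alpha^{(a)}\beta^{(b)}$ in $K$ is zero for $a+b\ge k$ and is $(-1)^ag$ for $a+b=k-1$. Hence
$$K(\alpha,\beta)=G(S\alpha,S\beta)$$
for a nondegenerate symmetric form $G$ on $\mathfrak g$ with coefficients in $\mathcal A$.

Put $X=S\alpha$ and $Y=S\beta$. Then (9) and (10) give
$$\alpha\cdot P\beta+\beta\cdot P\alpha=(\partial G)(X,Y)+G(NX,Y)+G(X,NY)+G(P\alpha,Y)+G(X,P\beta).$$
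The pair $(X,P\alpha)\in\mathfrak g\oplus V$ freely parametrizes the $k$-jet of $\alpha$, and likewise for $\beta$. Therefore
$$\partial G+N^TG+GN=0,\qquad G(S\alpha,v)=\alpha\cdot v\quad(v\in V). \tag{11}$$

Suppose $G$ is not constant, and let $u^{(m)}$, $m\ge0$, be the highest derivative on which it depends. Since $N$ depends only on $u$, differentiating the first equation of (11) with respect to $u^{(m+1)}$ gives $\partial G/\partial u^{(m)}=0$. This is a contradiction.

So $G=\langle\,,\rangle$ is constant, and $N(u)$ is skew for all $u$. Thus $D$ and $\operatorname{ad}V$ are skew. Since $\operatorname{ad}(DX)=[D,\operatorname{ad}X]$ and $F_k=\mathfrak g$, every $\operatorname{ad}X$ is skew. That is, the form is invariant.

The second equation of (11) says that $\pi S=\mathrm{id}$. It also gives $\langle F_{k-1},V\rangle=0$, because $F_{k-1}$ is the image of the jets whose zeroth component vanishes. Hence $\mathcal D=(\mathfrak g,D,V)$ is a datum, and $P=P_{\mathcal D}$ by (9).

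### 3.4. Uniqueness

We recover the datum intrinsically. Given $P$ and a point $o$, evaluate everything on the constant function $u\equiv o$. Let $\mathfrak g_o$ be the space of solutions $\alpha:\mathbb R\to T_o^*U$ of the constant-coefficient equation $P\alpha=0$. Equip it with

* the operator $d/dx$;
* the form $K$;
* the subspace of solutions with $\alpha(0)=\dots=\alpha^{(k-2)}(0)=0$;
* the operation $[\alpha,\beta]$ defined by $\int[\alpha,\beta]\cdot v=\int\alpha\cdot P'[v]\beta$ for all compactly supported $v$.

A point transformation with Jacobian $J$ replaces $P$ by $JPJ^T$. The map $\tilde\alpha\mapsto J(o)^T\tilde\alpha$ identifies all four structures. For the last one, the terms containing the variation of $J$ vanish because $P\alpha=P\beta=0$.

Now take $P=P_{\mathcal D}$ and $o=0$. By (2), the solutions are $\alpha=\pi e^{xD}X$ with $X\in\mathfrak g$, and $S\alpha=e^{xD}X$. This identifies $\mathfrak g_o$ with $\mathfrak g$, the operator $d/dx$ with $D$, and the distinguished subspace with $F_{k-1}^\perp=V$. By (5) and (6), it also identifies the forms and the brackets.

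So equivalent germs have isomorphic data, and the converse is clear. Finally, an abelian $\mathfrak g$ gives constant coefficients in (4), while constant coefficients give $P'[v]=0$ and hence an abelian $\mathfrak g_o$. This proves Theorem A. ∎

Moving the base point to $u_0\in V$ only replaces $D$ by $D+\operatorname{ad}u_0$. So, up to isomorphism, the metric Lie algebra does not depend on the base point in a connected domain.

## 4. Homogeneous operators

### Proof of Theorem B

A pair $(\mathfrak g,D)$ as in the theorem is a datum with $V=\mathfrak g_1$. Its grading is recovered as $\mathfrak g_j=D^{j-1}V$. The only nonzero blocks of $N$ are the $N_j$, so (4) gives (3), which is homogeneous.

Conversely, let $P$ be homogeneous and use §3.4. On a constant function, $P=g(o)\partial^k$. Hence
$$\mathfrak g_o=\bigoplus_{j=1}^k\mathfrak g_j,\qquad\mathfrak g_j=x^{k-j}\,T_o^*U,\qquad V=\mathfrak g_1,\qquad D=d/dx.$$
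By homogeneity, the bracket is a constant-coefficient bidifferential expression with exactly $k$ derivatives in each term. So $[\mathfrak g_i,\mathfrak g_j]\subset\mathfrak g_{i+j}$.

Each term of $K$ has exactly $k-1$ derivatives, and $K$ is independent of $x$ on solutions. So $K$ pairs $\mathfrak g_i$ only with $\mathfrak g_{k+1-i}$. Theorem A completes the proof. ∎

### Proof of Theorem C

**Algebras and charts.** Let $\mathfrak d$ be as in the theorem. Choose a nonzero $\ell\in\mathfrak d_k=\mathfrak d_1^*$ and a regular $y_0$ with $\ell(y_0)=1$. This is possible because regularity is a Zariski open condition. The element $\ell$ is central, so
$$\mathfrak g=\ell^\perp/\mathbb R\ell$$
is a $k$-graded metric Lie algebra, with the skew derivation $D=\operatorname{ad}y_0$.

If $[y_0,X]=c\ell$, pairing with $y_0$ gives $c=0$. Regularity therefore makes $D$ injective on $\mathfrak g_j$ for $j<k$. Since $\dim\mathfrak g_1=\dim\mathfrak g_k=n$, the pair $(\mathfrak g,D)$ is as in Theorem B.

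Identifying $\mathfrak g$ with $\{y_0,\ell\}^\perp$, we recover $\mathfrak d=\mathbb Ry_0\oplus\mathfrak g\oplus\mathbb R\ell$ from this pair by
$$[y_0,X]=DX,\qquad[X,Y]_{\mathfrak d}=[X,Y]_{\mathfrak g}+\langle DX,Y\rangle\,\ell .$$
This is the double extension of Medina and Revoy [MR]. For any pair $(\mathfrak g,D)$ in Theorem B, these formulas define a $k$-graded metric Lie algebra in which $y_0$ is regular.

Write $y=y_0+u$. The operator (3) then lives on the affine hyperplane $\{\ell=1\}\subset\mathfrak d_1$, and its factors $N_j$ are induced by $\operatorname{ad}y$. It does not depend on $y_0$. Call it $P_{\mathfrak d,\ell}$. Every operator (3) has this form.

**Change of chart.** Up to an affine change of coordinates, a projective reciprocal transformation is
$$\tilde y=y/\rho,\qquad\partial=\rho\,\tilde\partial,\qquad\rho=\tilde\ell(y),$$
for a nonzero $\tilde\ell\in\mathfrak d_1^*$. Define $J:\ker\ell\to\ker\tilde\ell$ by $Jv=v-\tilde\ell(v)\tilde y$, so that $d\tilde y=\rho^{-1}J\,dy$. The transformation rule for operators [LSV, §2] is
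$$\tilde P=\rho^{-1}ZPZ^\dagger,\qquad Z=J-\tilde y_x\,\partial^{-1}\tilde\ell=\partial J\partial^{-1}.$$
It sends $P=\partial R\,\partial$ to $\tilde\partial\,JRJ^T\partial$.

We have $[\tilde y,\tilde y]=0$ and $\langle\tilde y,[\tilde y,\cdot]\rangle=0$. For $k\ge3$, the factors in the two charts are therefore related by
$$\tilde N_1J=\rho^{-1}N_1,\qquad\tilde N_j=\rho^{-1}N_j\ \ (1<j<k-1),\qquad J^T\tilde N_{k-1}=\rho^{-1}N_{k-1}.$$
For $k=2$ the relation is $J^T\tilde N_1J=\rho^{-1}N_1$.

Substitute these into (3). Each $\tilde N_j^{-1}$ supplies a factor $\rho$, which turns the next $\tilde\partial$ into $\partial$. So if $P_{\mathfrak d,\ell}=\partial R\,\partial$, then $P_{\mathfrak d,\tilde\ell}=\tilde\partial\,JRJ^T\partial$.

Thus the projective transforms of $P_{\mathfrak d,\ell}$ are exactly the operators $P_{\mathfrak d,\tilde\ell}$, in arbitrary affine coordinates. Suppose one of them equals $P_{\mathfrak d',\ell'}$. Theorem B, applied at a common regular point, gives an isomorphism of the corresponding pairs $(\mathfrak g,D)$. Hence their double extensions $\mathfrak d$ and $\mathfrak d'$ are isomorphic. ∎

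## 5. Explicit cases

### 5.1. Orders two, three and four

The bracket of $\mathfrak d$ is encoded by its Cartan 3-form $\langle[X,Y],Z\rangle$. The Jacobi identity is the vanishing of a 4-form. Both forms vanish automatically unless the degrees of their arguments add up to $k+1$. This gives the following descriptions, subject to the existence of a regular element.

* For $k=2$, the structure is an arbitrary 3-form on $\mathfrak d_1$, as in [VV].
* For $k=3$, it is a map $\psi:\Lambda^2\mathfrak d_1\to W$ into an $n$-dimensional quadratic space, with $\langle\psi\wedge\psi\rangle=0$, as in [BP, FPV2].
* For $k=4$, it is a pair of maps $\psi:\Lambda^2\mathfrak d_1\to W$ and $\chi:\mathfrak d_1\to\Lambda^2W^*$, with $\dim W=n$ and
$$\chi(a)\psi(b,c)+\chi(b)\psi(c,a)+\chi(c)\psi(a,b)=0. \tag{12}$$

Put $\psi_y=\psi(y,\cdot)|_{\ker\ell}$. The homogeneous DN operators of order four are therefore, up to point transformations, exactly
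$$P=-\,\partial\,\psi_y^{-1}\,\partial\,\chi(y)^{-1}\,\partial\,(\psi_y^T)^{-1}\,\partial .$$
When $n=2$, we have $\chi=\ell\otimes\varepsilon$ for a linear form $\ell$ and an area form $\varepsilon$. Then (12) says that $\psi$ vanishes on $\Lambda^2\ker\ell$. So every two-component homogeneous operator of order four is projectively equivalent to one with constant coefficients.

### 5.2. Nontrivial examples in every order

Let $\mathfrak n$ be any positively graded finite-dimensional Lie algebra. Give $\mathfrak h=\mathfrak n\ltimes\mathfrak n^*$ its natural metric. The grading extends to an invertible skew derivation $\delta$ of $\mathfrak h$.

For $k\ge2$, take $\mathfrak g=\mathfrak h\otimes t\mathbb R[t]/(t^{k+1})$ and $D=t\delta$. Set $\langle at^i,bt^j\rangle=\langle a,b\rangle$ if $i+j=k+1$, and $0$ otherwise. Theorem B gives the Hamiltonian operator
$$\partial\,\big((\delta+\operatorname{ad}u)^{-1}\partial\big)^{k-1},\qquad u\in\mathfrak h.$$

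If $\mathfrak n$ is a direct sum of two non-abelian graded algebras, this operator is not projectively equivalent to a constant one. Indeed, otherwise the Cartan form of $\mathfrak d$ would vanish on a hyperplane, and so the Cartan form of $\mathfrak g$ would be divisible by a linear form. A sum of two nonzero 3-forms in disjoint variables is never divisible by a linear form.

### 5.3. Scalar operators

De Sole, Kac and Wakimoto [DSKW] found the operators $H_k=\partial^2(u^{-1}\partial)^{k-3}\partial$. They classified scalar Hamiltonian operators through order 13, up to contact transformations. For homogeneous operators we can treat all orders.

**Corollary 3.** *A scalar homogeneous DN operator is locally point-equivalent to $\pm\partial^k$ or $\pm H_k$.*

*Proof.* Skew-adjointness forces $k$ to be odd. For $k\le3$, the Cartan form of $\mathfrak g$ vanishes because $\dim\mathfrak g_1=1$.

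Let $k\ge5$. The map $y\mapsto\operatorname{ad}y|_{\mathfrak d_2}$ is a nonzero linear form, which we take as $\ell$. In this chart $\mathfrak g$ has the basis $e_j=D^{j-1}e_1$, with $[e_1,e_2]=0$.

Suppose $\mathfrak g$ is not abelian, and let $m$ be minimal such that some $[e_i,e_{m-i}]$ is nonzero. Applying $D$ to $[e_i,e_{m-1-i}]=0$ gives
$$[e_i,e_{m-i}]=(-1)^{i-1}c\,e_m,\qquad c\ne0.$$
By antisymmetry $m$ is odd, so $m=2h-1\ge5$. Also $m<k$, since $c\langle e_1,e_m\rangle=\langle e_1,[e_1,e_{m-1}]\rangle=0$.

Write $[e_i,e_{m+1-i}]=b_ie_{m+1}$. Applying $D$ again gives $b_i+b_{i+1}=(-1)^{i-1}c$. Since $b_h=0$, we get $b_1=(h-1)c$. Hence
$$[e_1,[e_2,e_{m-2}]]=-(h-1)c^2e_{m+1}\ne0.$$
But $e_1$ commutes with $e_2$ and $e_{m-2}$, so this contradicts the Jacobi identity.

Thus $\mathfrak d$ is the double extension of an abelian algebra. In any chart, $N_2,\dots,N_{k-2}$ are then constant multiples of the single affine function $\ell(y)$. The factors $N_1$ and $N_{k-1}=-N_1^T$ are constant because $n=1$. An affine change of $u$ in (3) gives the result. ∎

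### 5.4. Compatible pairs

Let $P_k$ and $P_m$ be homogeneous skew-adjoint operators of degrees $k>m$. They are compatible Hamiltonian operators if and only if $P_k+P_m$ is Hamiltonian, because the three Schouten brackets have different degrees. So Theorem A covers all such pairs in which $P_k$ has invertible leading coefficient. For degrees 3 and 1 the answer is as follows.

**Corollary 4.** *Germs of such pairs $(P_3,P_1)$, up to point transformations, correspond bijectively to isomorphism classes of the following objects:*

* *a $\mathbb Z/2$-graded metric Lie algebra $\mathfrak k\oplus\mathfrak p$, with even part $\mathfrak k$ of dimension $n$, odd part $\mathfrak p$ of dimension $2n$, and $\mathfrak k\perp\mathfrak p$;*
* *an $n$-dimensional isotropic subspace $V\subset\mathfrak p$;*
* *a skew derivation $D$ that exchanges parities and satisfies $DV=\mathfrak k$.*

*Proof.* Apply §3.4 to $P_3+P_1$. Let $\mathfrak p$ be the space of solutions that are even in $x$, and $\mathfrak k$ the space of those that are odd. Each term of the bracket has an odd number of derivatives, and each term of $K$ has an even number. This gives the stated structure.

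Conversely, these objects form a datum, because $D:\mathfrak k\to\mathfrak p/V=V^*$ is minus the transpose of $D:V\to\mathfrak k$. Choose an isotropic complement of $V$ in $\mathfrak p$ and identify it with $V^*$. Let $\Psi$ and $\Phi$ be the restrictions of $N(u)$ to $V$ and $V^*$. Solving (2) gives $P_{\mathcal D}=P_3+P_1$, where
$$P_3=-\partial\,\Psi^{-1}\partial\,(\Psi^T)^{-1}\partial,\qquad P_1=-\partial\,\Psi^{-1}\Phi-\Phi^T(\Psi^T)^{-1}\partial .\qquad∎$$

The expression for $P_1$ has the shape of the structure formula of [LOV] in the local case. For $\mathfrak{sl}_2$ with $V=\mathbb Re$ and $D=\operatorname{ad}f$, one obtains the Virasoro operator $-\frac12\partial^3+2u\partial+u'$.

## 6. Poisson cohomology and conservation laws

The variational Poisson cohomology was known for operators with constant coefficients [Ge, DSK] and for the affine and Virasoro brackets [BDSK]. One formula covers all DN operators.

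**Theorem D.** *For a DN operator on a ball, with datum $(\mathfrak g,D,V)$, the variational Poisson cohomology is*
$$H^p(P)\cong H^{p+1}(\mathbb RD\ltimes\mathfrak g;\mathbb R),\qquad p\ge0.$$
*In particular, it is finite-dimensional and vanishes for $p>nk$.*

*Proof.* The kernel of $\partial$ on $\hat{\mathcal A}$ is $\mathbb R$. So in degrees $p\ge0$, the cohomology of $\hat{\mathcal A}/\partial\hat{\mathcal A}$ equals that of the mapping cone of $\partial$, whose degree $p$ part is $\hat{\mathcal A}^p\oplus\hat{\mathcal A}^{p+1}$.

By Lemma 1 and the Poincaré lemma, restriction to the zero jet is a quasi-isomorphism $\Omega\otimes\Lambda(\xi)\to\Lambda(\xi)$. By §3.2, it intertwines $\partial$ with the derivation $\xi\mapsto D\xi$. So it induces a quasi-isomorphism of the two cones.

Up to signs, $\Lambda(\xi)$ is the Chevalley–Eilenberg complex of $\mathfrak g$, and the cone of $D$ on it is the complex of $\mathbb RD\ltimes\mathfrak g$ shifted by one. ∎

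A system $u_t=\phi$ *preserves* $P$ if $P'[\phi]=\phi_*P+P\phi_*^\dagger$, where $\phi_*$ is the linearization of $\phi$. For systems of conservation laws, this condition was solved for $k=2$ in [VV] and for $k=3$ in [FPV3].

**Theorem E.** *Let $P$ be the operator (3), with $k\ge2$. The systems of hydrodynamic type $u_t=a(u)u_x$ that preserve $P$ are exactly*
$$u_t=\partial f,\qquad f=N_1(u)^{-1}Au,$$
*where $A$ is a skew derivation of $\mathfrak g$ of degree one that commutes with $D$.*

*Proof.* Put $\xi=S\theta$, so that $\partial\xi=N\xi+du$. This $\xi$ satisfies (8). Indeed, both sides of (8) have the same image under $\pi$, by (6). Both are sent by $L$ to $[du,\xi]$. Their difference vanishes by (4). So Lemma 2 applies to $\xi$.

*Necessity.* Suppose $\phi=a(u)u_x$ preserves $P$. Its cotangent lift is the evolutionary derivation $T$ with $Tu=\phi$ and $T\theta=-\phi_*^\dagger\theta$. It commutes with $Q$, because $[T,Q]$ is the derivation attached to the Lie derivative of $P$ along $\phi$ [LZ].

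By Lemma 2, $T\xi=M\xi+df$ with $M=A+\operatorname{ad}f$. The component $\xi_j$ has weight $-j$, and $T$ raises weight by one. So $A$ has degree one, and $f$ is a $V$-valued function of $u$ with $f(0)=0$.

The identity $T\partial\xi=\partial T\xi$ reads
$$[\phi,\xi]+N(M\xi+df)+d\phi=[\partial f,\xi]+M(N\xi+du)+d(\partial f).$$
The terms without $\xi$ give $\phi=\partial f$ in $\mathfrak g_1$ and $N\,df=M\,du$ in $\mathfrak g_2$. The second equation integrates to $N(u)f=Au$. The remaining terms give $[N,M]=0$, and at $u=0$ this is $[D,A]=0$.

Finally, $\pi M\xi=T\theta=f_u^T\partial\theta=f_u^T\pi N\xi$. So for $v\in V$ and $X\in\mathfrak g$,
$$\langle v,MX\rangle=\langle f_uv,NX\rangle=-\langle Nf_uv,X\rangle=-\langle Mv,X\rangle. \tag{13}$$
At $u=0$, this says that the sum of $A$ and its adjoint vanishes on $V$. That sum commutes with $D$, so it vanishes on $\mathfrak g$. Thus $A$ is skew.

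*Sufficiency.* Given $A$, define $f$ as in the statement, and put $M=A+\operatorname{ad}f$ and $\phi=\partial f$. The equation $Nf=Au$ gives $[N,M]=0$. Differentiating it gives $Nf_u=M|_V$.

Put $\eta=MS\beta+f_uP\beta$. Then
$$L\eta=[\phi,S\beta]+\phi_*P\beta.$$
Since $M$ is skew, (13) holds, and so $\pi\eta=f_u^T\partial\beta=-\phi_*^\dagger\beta$. By (6), for compactly supported $\alpha$ and $\beta$,
$$\int\alpha\cdot P'[\phi]\beta=\int\alpha\cdot\phi_*P\beta-\int\langle S\alpha,L\eta\rangle=\int\alpha\cdot\phi_*P\beta+\int P\alpha\cdot\pi\eta .$$
The right side equals $\int\alpha\cdot(\phi_*P+P\phi_*^\dagger)\beta$, as required. ∎

The relation $Df+[u,f]=Au$ consists of $n$ linear equations in the Plücker coordinates $u^i$, $f^i$ and $u^if^j-u^jf^i$. So the line congruence attached to such a system is linear in every order, as it is in orders 2 and 3.

## References

[BDSK] B. Bakalov, A. De Sole, V. Kac, *Computation of cohomology of Lie conformal and Poisson vertex algebras*, Selecta Math. 26 (2020).

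[BKM] A. Bolsinov, A. Konyaev, V. Matveev, *Applications of Nijenhuis geometry III: Frobenius pencils and compatible non-homogeneous Poisson structures*, arXiv:2112.09471.

[BLM] H. Bursztyn, H. Lima, E. Meinrenken, *Splitting theorems for Poisson and related structures*, J. Reine Angew. Math. 754 (2019).

[BP] A. Balandin, G. Potëmin, *On non-degenerate differential-geometric Poisson brackets of third order*, Russian Math. Surveys 56:5 (2001), 976–977.

[CC] G. Carlet, M. Casati, *On the structure of homogeneous local Poisson brackets*, arXiv:2505.01138.

[CV] M. Casati, R. Vitolo, *Doyle–Potëmin canonical form of homogeneous Hamiltonian operators*, arXiv:2612.04213.

[DN1] B. Dubrovin, S. Novikov, *Hamiltonian formalism of one-dimensional systems of hydrodynamic type and the Bogolyubov–Whitham averaging method*, Soviet Math. Dokl. 27 (1983).

[DN2] B. Dubrovin, S. Novikov, *On Poisson brackets of hydrodynamic type*, Soviet Math. Dokl. 30 (1984).

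[Do] P. Doyle, *Differential geometric Poisson bivectors in one space variable*, J. Math. Phys. 34 (1993).

[DS] V. Drinfeld, V. Sokolov, *Lie algebras and equations of Korteweg–de Vries type*, J. Soviet Math. 30 (1985).

[DSK] A. De Sole, V. Kac, *The variational Poisson cohomology*, arXiv:1106.0082.

[DSKW] A. De Sole, V. Kac, M. Wakimoto, *On classification of Poisson vertex algebras*, Transform. Groups 15 (2010), 883–907.

[FPV1] E. Ferapontov, M. Pavlov, R. Vitolo, *Projective-geometric aspects of homogeneous third-order Hamiltonian operators*, J. Geom. Phys. 85 (2014), 16–28.

[FPV2] E. Ferapontov, M. Pavlov, R. Vitolo, *Towards the classification of homogeneous third-order Hamiltonian operators*, Int. Math. Res. Not. (2016).

[FPV3] E. Ferapontov, M. Pavlov, R. Vitolo, *Systems of conservation laws with third-order Hamiltonian structures*, arXiv:1703.06173.

[Ge] E. Getzler, *A Darboux theorem for Hamiltonian operators in the formal calculus of variations*, Duke Math. J. 111 (2002).

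[Ko] A. Konyaev, *Geometry of inhomogeneous Poisson brackets, multicomponent Harry Dym hierarchies and multicomponent Hunter–Saxton equations*, arXiv:2112.05635.

[LOV] P. Lorenzoni, S. Opanasenko, R. Vitolo, *Compatible pairs of Hamiltonian operators of the first and third orders*, arXiv:2602.14739.

[LSV] P. Lorenzoni, S. Shadrin, R. Vitolo, *Miura-reciprocal transformations and localizable Poisson pencils*, arXiv:2301.04475.

[LZ] S.-Q. Liu, Y. Zhang, *Bihamiltonian cohomologies and integrable hierarchies I: a special case*, Comm. Math. Phys. 324 (2013).

[Mo] O. Mokhov, *Symplectic and Poisson structures on loop spaces of smooth manifolds, and integrable systems*, Russian Math. Surveys 53:3 (1998).

[MR] A. Medina, P. Revoy, *Algèbres de Lie et produit scalaire invariant*, Ann. Sci. École Norm. Sup. 18 (1985).

[Ol] P. Olver, *Applications of Lie Groups to Differential Equations*, 2nd ed., Springer, 1993.

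[Po] G. Potëmin, *On Poisson brackets of differential-geometric type*, Soviet Math. Dokl. 33 (1986); *On third-order Poisson brackets of differential geometry*, Russian Math. Surveys 52:3 (1997), 617–618.

[VV] P. Vergallo, R. Vitolo, *Projective geometry of homogeneous second order Hamiltonian operators*, arXiv:2203.04237.
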